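\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ex}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\V}{\mathrm{V}}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Gelfand--Kirillov dimensions of simple modules\\ over semisimple Lie algebras}
\author{Claude}
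\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\g$ be a complex semisimple Lie algebra and let $I$ be a primitive ideal with $\GK \U(\g)/I=2s>0$. We prove that the Gelfand--Kirillov dimensions of the simple modules with annihilator $I$ are exactly the integers $s,s+1,\ldots,2s-1$. In rank at least $2$ we also show that a very general element of large degree generates a maximal left ideal in every simple minimal primitive quotient. This gives simple $\U(\h)$-free modules of the largest possible dimension.
\end{abstract}

\section{Introduction and description of the results}

The simple modules over a complex semisimple Lie algebra $\g$ have been classified only for $\g=\mathfrak{sl}_2$, see \cite{Bl} and, for recent explicit results, \cite{GKM}. For larger algebras one studies special classes: highest weight modules (see \cite{Ja}), weight modules with finite dimensional weight spaces (see \cite{Ma}), Whittaker modules (see \cite{Ko,BM}), and modules which are free or finitely generated over the enveloping algebra of a Cartan subalgebra $\h$ (see \cite{N1,N2,Me}). To judge how much of the whole picture such classes cover, one should first know how large a simple module can be.

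Put $\U=\U(\g)$. Let $I\subset\U$ be a primitive ideal of infinite codimension and write $\GK\U/I=2s$. Every simple module $S$ with annihilator $I$ satisfies
\begin{equation}\label{bounds}
s\le \GK S\le 2s-1,
\end{equation}
where the first inequality is due to Gabber and Joseph, see \cite[Chapter 9]{KL}. Modules with $\GK S=s$ are called \emph{holonomic}. Simple highest weight modules, Kostant's Whittaker modules and the modules of \cite{N1} are all holonomic.

Stafford \cite{St2} discovered non-holonomic simple modules, over Weyl algebras and over $\mathfrak{sl}_2\times\mathfrak{sl}_2$. Bernstein and Lunts \cite{BL} showed that for the second Weyl algebra and for $\mathfrak{sl}_2\times\mathfrak{sl}_2$ such modules are the generic ones, and Lunts \cite{Lu} extended this to all higher Weyl algebras. Further examples over rings of differential operators are found in \cite{Co,CP}. As far as we know, it has remained open whether the upper bound in \eqref{bounds} is attained for general $\g$ and $I$, and which intermediate values occur. We answer both questions.

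\begin{thm}\label{main}
Let $I$ be a primitive ideal of $\U$ with $\GK\U/I=2s>0$. There is a simple $\g$-module with annihilator $I$ and Gelfand--Kirillov dimension $d$ if and only if $d$ is an integer with $s\le d\le 2s-1$. For each such $d>s$ there are continuum many nonisomorphic ones.
\end{thm}

\begin{cor}\label{range}
Let $\g$ be simple with dual Coxeter number $h^\vee$. The Gelfand--Kirillov dimensions of the infinite dimensional simple $\g$-modules are exactly the integers $d$ with
\[h^\vee-1\le d\le\dim\g-\dim\h-1.\]
\end{cor}

\begin{ex}
For $\g=\mathfrak{sl}_{n+1}$ the $\U(\h)$-free modules of \cite{N1} have dimension $n$, and holonomic modules have dimension at most $\frac12(n^2+n)$. By Corollary~\ref{range}, simple modules exist in each of the dimensions $n,n+1,\ldots,n^2+n-1$. For $E_8$ holonomic modules stop at $120$, while simple modules exist in all dimensions from $29$ to $239$.
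\end{ex}

Simple modules of the largest dimension turn out to be generic. Below, \emph{very general} means outside a countable union of proper closed subsets.

\begin{thm}\label{generic}
Let $u\in\U$ have sufficiently large degree and very general principal symbol.
\begin{enumerate}[$($i$)$]
\item If $S$ is an infinite dimensional simple module on which $u$ does not act injectively, then $\GK S=\GK(\U/\Ann S)-1$.
\item Let $I$ be a maximal ideal such that $\GK\U/I\ge4$ and $\gr I$ is generically reduced. Then $I+\U u$ is a maximal left ideal.
\item Let $\dim\h\ge2$ and let $\U_\lambda$ be a minimal primitive quotient of $\U$ which is a simple ring. Then $\U_\lambda/\U_\lambda u$ is a simple module of dimension $\dim\g-\dim\h-1$, and it is free over $\U(\h)$.
\end{enumerate}
\end{thm}

The ring $\U_\lambda$ is simple, for instance, if $\lambda$ is non-integral on every coroot. The rank in (iii) is infinite. Recall that $\U(\h)$-free modules of finite rank exist only in types $A$ and $C$, see \cite{N2,Me}. Our modules are not explicit: their coefficients are very general, and we give no bound for the degree of $u$.

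Section~\ref{prel} contains preliminaries. In Section~\ref{geo} we show that a very general hypersurface in a nilpotent orbit, or in a Whittaker reduction of it, has no smaller conical coisotropic subvarieties. The idea of deducing simplicity from such a statement is taken from \cite{BL}. The proofs in \cite{BL,Lu,CP} analyze singular points of a foliation on a smooth projective variety. Our varieties are singular, and we degenerate the hypersurface to a reducible one instead, in the spirit of \cite{GH}. In Section~\ref{supp} we show that a simple module cannot be supported on the boundary of the orbit attached to its annihilator. In Section~\ref{simples} we construct the simple modules. They are Whittaker modules in the general sense of \cite{BM}.

\section{Preliminaries}\label{prel}

Let $G$ be the simply connected group with Lie algebra $\g$, and let $\nu$ be the number of positive roots. We identify $\g$ with $\g^*$ by the Killing form and denote the nilpotent cone by $\mathcal N$.

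\subsection{Primitive ideals}
Throughout, $I$ is a primitive ideal of infinite codimension and $A=\U/I$. We use the following facts from \cite{Ja,Jo}. The algebra $A$ is prime and noetherian, and it has a central character. The zero set of $\gr I$ is the closure of one nilpotent orbit $\Orb$, and $\dim\Orb=\GK A=2s$. There is a smallest nonzero ideal $J\subset A$. It satisfies $J^2=J$, and the associated variety of $A/J$ lies in $\overline\Orb\setminus\Orb$. A simple $A$-module $S$ is faithful if and only if $JS=S$.

The next lemma is a special case of Stafford's noncommutative Forster--Swan theorem \cite{St1}. For reduced rank and Krull dimension, see \cite{MR}.

\begin{lemma}\label{gens}
Let $C$ be a finitely generated right $A$-module of reduced rank $\rho$ with $CJ=C$. Then $C$ is generated by $\rho+\dim\g+1$ elements.
\end{lemma}
\begin{proof}
After factoring out $\rho$ suitable elements, we may assume that $C$ is torsion. Since $J^2=J$, the finitely generated right modules killed by $J$ form a Serre subcategory $\mathcal S_0$. Let $\mathcal S_\alpha$ consist of the modules of Krull dimension less than $\alpha$ modulo $\mathcal S_0$. Every finitely generated module lies in $\mathcal S_{\dim\g+1}$, and modules in $\mathcal S_{\alpha+1}$ have finite length modulo $\mathcal S_\alpha$.

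We claim that a torsion module $C\in\mathcal S_{\alpha+1}$ is cyclic modulo $\mathcal S_\alpha$. Let $D\subset C$ be simple modulo $\mathcal S_\alpha$. By induction on the length, $C/(cA+D)\in\mathcal S_\alpha$ for some $c$. The annihilator $L$ of $c$ is a nonzero right ideal, so $DL=DAL\supset DJ$. Hence $c'L\notin\mathcal S_\alpha$ for some $c'\in D$. The module $(c+c')A$ contains $c'L$. Modulo $\mathcal S_\alpha$ it therefore contains $D$ and equals $C$.

Applying the claim $\dim\g+1$ times we reach a quotient of $C$ killed by $J$. This quotient is zero, since $CJ=C$.
\end{proof}

\subsection{The Springer resolution}
Let $\B$ be the flag variety, $\omega$ the symplectic form on $T^*\B$, and $\mu:T^*\B\to\mathcal N$ the moment map. For a nilpotent orbit $\Orb'$ put $\delta(\Orb')=\nu-\frac12\dim\Orb'$. We recall three facts from \cite[Sections 1.3 and 3.3]{CG}.
\begin{itemize}
\item The fibers of $\mu$ over $\Orb'$ have dimension at most $\delta(\Orb')$.
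\item The intersection of $\Orb'$ with a maximal nilpotent subalgebra has dimension at most $\frac12\dim\Orb'$.
\item Every subvariety of the Steinberg variety $T^*\B\times_{\mathcal N}T^*\B$ is isotropic for $\omega\oplus(-\omega)$. In particular, subvarieties of fibers of $\mu$ are isotropic.
\end{itemize}

\begin{lemma}\label{springer}
Let $Y\subset T^*\B$ be irreducible and closed, and let $\Orb'$ be the orbit containing $\mu(y)$ for general $y\in Y$.
\begin{enumerate}[$($i$)$]
\item At a general point, $\omega|_Y$ is the pullback of the symplectic form of $\Orb'$.
\item If $Y$ is coisotropic, the general fibers of $\mu|_Y$ have dimension at least $\delta(\Orb')$.
\end{enumerate}
\end{lemma}
\begin{proof}
A general $y\in Y$ is a smooth point of $Y'=\overline{GY}$. Over $\Orb'$, the variety $Y'$ is a homogeneous fibration. Thus $T_yY'=\g y+T_yC$, where $C$ is the fiber through $y$. The space $T_yC$ is isotropic and lies in $\ker d\mu=(\g y)^\perp$. This gives (i).

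If $Y$ is coisotropic, then $(T_yY')^\perp\subset T_yY\cap\ker d\mu$. The space on the left has dimension at least $2\nu-\dim\Orb'-\delta(\Orb')=\delta(\Orb')$. Now (ii) follows by generic smoothness.
\end{proof}

By a \emph{family} in a variety $X$ we mean an irreducible closed subvariety $\Z\subset\Gamma\times X$ dominating a smooth irreducible curve $\Gamma$. Its fibers $\Z_\gamma$ have pure dimension $\dim\Z-1$.

\begin{lemma}\label{tangent}
Let $\Z$ be a family, $W$ a component of a fiber $\Z_0$, and $w\in W$ a general point. Then there are $\gamma_n\to0$, $\gamma_n\ne0$, and smooth points $z_n\to w$ of $\Z_{\gamma_n}$ such that $T_{z_n}\Z_{\gamma_n}\to T_wW$.
\end{lemma}
\begin{proof}
Take a divisor over $W$ in the normalization of $\Z$. Near a general point of it, the normalization is smooth and the map to $\Gamma$ is a power of a local analytic coordinate $\tau$. There the level set $\tau=0$ is immersed in $X$. Hence so are the nearby level sets, and their tangent spaces vary continuously.
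\end{proof}

\begin{lemma}\label{limit}
Let $\Z$ be a family in $\overline\Orb$ whose general fibers are closures of coisotropic subvarieties of $\Orb$. Then every component of every fiber is the closure of a coisotropic subvariety of $\Orb$.
\end{lemma}
\begin{proof}
Let $W$ be a component of $\Z_0$, let $d=\dim W$, and let $\Orb'$ be the orbit of a general point of $W$. Since $\mu$ is projective and surjective, there is a family $\mathcal Y$ in $T^*\B$ mapping generically finitely onto $\Z$. Some component $Y$ of $\mathcal Y_0$ maps generically finitely onto $W$.

By Lemma~\ref{springer}(i), $\omega$ has rank at most $2d-2s$ on the general fibers of $\mathcal Y$. By Lemma~\ref{tangent} the same bound holds on $Y$. By Lemma~\ref{springer}(i) again, it holds for the form of $\Orb'$ on $W$. But that rank is at least $2d-\dim\Orb'$, with equality only if $W$ is coisotropic. As $\Orb'\subset\overline\Orb$, the lemma follows.
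\end{proof}

\subsection{Some categories of modules}\label{whit}
Let $e$ be a nilpotent element and $h$ the neutral element of an $\mathfrak{sl}_2$-triple containing $e$. We allow $e=h=0$. Write $\g=\bigoplus\g(i)$ for the decomposition under $\ad h$, and let $\chi\in\g^*$ correspond to $e$. Let $\mathfrak l\subset\g(-1)$ be isotropic for the symplectic form $\chi([x,y])$. We call $(e,h,\mathfrak l)$ a \emph{datum}, and put
\[\m=\mathfrak l\oplus\bigoplus_{i\le-2}\g(i),\qquad j=\dim\m,\qquad \bM=\exp\m,\qquad\Sigma=\chi+\m^\perp\subset\g^*.\]
Then $\chi$ is a character of $\m$. Let $\W$ be the category of finitely generated $\g$-modules on which $\m_\chi=\{x-\chi(x)\mid x\in\m\}$ acts locally nilpotently. It contains $Q=\U/\U\m_\chi$, and it is closed under subquotients and under tensoring with finite dimensional modules. For the zero datum, $\W$ consists of all finitely generated modules.

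\begin{lemma}\label{data}
For every integer $j$ with $0\le j\le s$ there is a datum with $e\in\overline\Orb$ and $\dim\m=j$.
\end{lemma}
\begin{proof}
We prove this for all nilpotent orbits by induction on the dimension, the zero orbit being trivial. Take $e\in\Orb$ and put $\mathfrak u=\bigoplus_{i\ge2}\g(i)$. We have $s=\dim\mathfrak u+\frac12\dim\g(1)$, so varying $\mathfrak l$ gives all $j$ with $\dim\mathfrak u\le j\le s$. It suffices to find an orbit $\Orb'\subset\overline\Orb\setminus\Orb$ with $\frac12\dim\Orb'\ge\dim\mathfrak u-1$.

Let $\mathbf P$ be the parabolic subgroup with Lie algebra $\bigoplus_{i\ge0}\g(i)$. The centralizer of any $x\in\Orb\cap\mathfrak u$ has dimension $\dim\g(0)+\dim\g(1)$, so $\mathbf Px$ is open in $\mathfrak u$. Hence $\Orb\cap\mathfrak u=\mathbf Pe$ and $\mathfrak u\subset\overline\Orb$.

For $x\in\mathfrak u$ with component $x_2\in\g(2)$, consider the determinant of $(\ad x_2)^2:\g(-2)\to\g(2)$. This is a nonconstant polynomial on $\mathfrak u$ without zeros on $\mathbf Pe$. Let $\Orb'$ be the orbit of a general point of a component of its zero set. Then $\Orb'\subset\overline\Orb\setminus\Orb$ and $\dim\mathfrak u-1\le\dim(\Orb'\cap\mathfrak u)\le\frac12\dim\Orb'$.
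\end{proof}

\subsection{Gradings and filtrations}\label{filt}
Fix a datum. Giving $\g(i)$ degree $i+2$ defines the Kazhdan grading of $\C[\g^*]$ and the Kazhdan filtration $\K$ of $\U$, see \cite{GG}. Commutators lower the degree by $2$, and the Rees algebra is noetherian. The corresponding action of $\C^*$ on $\g^*$ preserves $\Sigma$ and all nilpotent orbits. The algebra $\gr Q=\C[\Sigma]$ is positively graded. For the zero datum we get the usual grading and filtration, with degrees doubled.

By \cite[Lemma 2.1]{GG}, $\Sigma$ is the product of the Slodowy slice at $e$ with a unipotent group containing $\bM$. Hence $\Sigma\simeq\bM\times\Sigma/\bM$, where $\Sigma/\bM=\operatorname{Spec}\C[\Sigma]^{\bM}$. If $e\in\overline\Orb$, then $\Sigma$ meets $\Orb$, and does so transversally. The Hamiltonian reduction
\[X_\Orb=(\Sigma\cap\Orb)/\bM\]
is then smooth and symplectic of dimension $2s-2j$, with a form of weight $2$. The coisotropic subvarieties of $\Orb$ contained in $\Sigma$ are exactly the preimages of the coisotropic subvarieties of $X_\Orb$.

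\begin{lemma}\label{lift}
Every homogeneous $P\in\C[\Sigma]^{\bM}$ is the symbol of an element $u\in Q$ with $\m_\chi u=0$. Right multiplication by $u$ is an endomorphism of $Q$.
\end{lemma}
\begin{proof}
We argue as in \cite[Section 5]{GG}. Filter the Chevalley--Eilenberg complex of $\m$ with coefficients in $Q$, where $x\in\m\cap\g(i)$ acts as $x-\chi(x)$ and has degree $i$. The filtration is bounded below, and the graded complex is that of $\C[\Sigma]$. Since $\Sigma\simeq\bM\times\Sigma/\bM$, we have $H^1(\m,\C[\Sigma])=0$. Thus every invariant lifts.
\end{proof}

A filtration $\K_kM$ of a finitely generated $\U$-module is \emph{good} if its Rees module is finitely generated. Any two good filtrations are equivalent. Let $\V(M)\subset\g^*$ be the support of $\gr M$, and let $\mult_Y M$ be the multiplicity of $\gr M$ along a component $Y$. These do not depend on the good filtration, and they are additive on short exact sequences in the usual sense. We have $\V(F\otimes M)=\V(M)$ for finite dimensional $F\neq0$. Ideals of $\U$ are stable under $\ad h$, so their graded ideals are the usual ones. Hence $\V(M)\subset\overline\Orb$ if $M$ is an $A$-module, and $\V(M)\cap\Orb=\varnothing$ if moreover $JM=0$.

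By Gabber's theorem \cite{Ga}, the radical ideal of $\V(M)$ is closed under the Poisson bracket. Here one applies the theorem to the Rees algebra modulo $\hbar^4$, viewed as an algebra over the dual numbers with $\varepsilon=\hbar^2$. In particular, if $M$ is an $A$-module, then $\V(M)\cap\Orb$ is coisotropic in $\Orb$.

\begin{lemma}\label{growth}
Let $0\ne M\in\W$. Then $\varnothing\ne\V(M)\subset\Sigma$ and $\GK M=\dim\V(M)$. For $d\ge\GK M$ and any good filtration,
\[\deg_dM:=\lim_{k\to\infty}k^{-d}\dim\K_kM=\sum_{Y}c_Y\mult_YM,\]
where $Y$ runs over the $d$-dimensional components of $\V(M)$, and $c_Y>0$ depends only on $Y$.
\end{lemma}
\begin{proof}
Let $M_0$ be a finite dimensional $\m$-stable generating subspace, and put $\K_kM=\K_k\U\cdot M_0$. Long products of elements of $\m_\chi$ kill $M_0$, and $\g/\m$ lies in positive degrees. Let $\U^k$ denote the usual filtration. By the PBW theorem there is a constant $c$ with $\K_kM\subset\U^{k+c}M_0$ and $\U^kM_0\subset\K_{ck}M$. The symbols of $\m_\chi$ act nilpotently on $\gr M$. All claims now follow from the theory of Hilbert functions.
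\end{proof}

\begin{lemma}\label{cut}
Let $M$ have a good filtration, and let $\varphi$ be a filtered endomorphism of some degree which induces multiplication by $P\in\C[\g^*]$ on $\gr M$. If $P$ acts injectively on the localization $(\gr M)_y$ at a point $y$, then $(\gr(M/\varphi M))_y=(\gr M/P\gr M)_y$.
\end{lemma}
\begin{proof}
Let $C$ be the cokernel of $\varphi$ on the Rees module, and let $C'\subset C$ be its $\hbar$-torsion. We have an exact sequence
\[0\longrightarrow C'/\hbar C'\longrightarrow\gr M/P\gr M\longrightarrow\gr(M/\varphi M)\longrightarrow0.\]
By the snake lemma, $\ker(\hbar|_C)$ is a quotient of $\ker(P|_{\gr M})$, so it vanishes at $y$. The module $C'$ has a finite filtration whose factors embed in $\ker(\hbar|_C)$. Hence $C'/\hbar C'$ vanishes at $y$.
\end{proof}

\section{Coisotropic subvarieties of a generic hypersurface}\label{geo}

In this section $R=\bigoplus_{a\ge0}R_a$ is a finitely generated graded domain with $R_0=\C$, and $X=\operatorname{Spec}R$ has dimension $2m\ge4$. We are given a nonempty smooth open conical subset $X^{\rm sy}\subset X\setminus\{0\}$ with a symplectic form $\omega$ of weight $w>0$. An irreducible closed conical subvariety of $X$ is called \emph{coisotropic} if it is the closure of a coisotropic subvariety of $X^{\rm sy}$. We assume:
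\begin{itemize}
\item[(L)] If the general fibers of a conical family in $X$ are coisotropic, then so is every component of every fiber.
\end{itemize}
By Lemma~\ref{limit}, this holds for the closure in $\Sigma/\bM$ of each connected component of $X_\Orb$.

Fix a countable algebraically closed field $\Bbbk\subset\C$ over which all of this is defined. A point of an irreducible variety is \emph{generic} over a field of definition if it lies in no proper closed subvariety defined over that field. If no field is mentioned, we mean $\Bbbk$. Generic points are very general, and any two are conjugate under $\operatorname{Aut}(\C/\Bbbk)$. Choose $a_0$ such that $R_{a_0}$ generates $\bigoplus_nR_{na_0}$. Elements of $R$ used to define hypersurfaces will always have degree divisible by $a_0$.

\begin{thm}\label{minimal}
Let $a$ be a sufficiently large multiple of $a_0$ and let $P\in R_a$ be generic. Then every coisotropic subvariety of $X$ on which $P$ vanishes has dimension $2m-1$.
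\end{thm}

\subsection{Technical lemmas}
After rescaling the grading, we may assume that $\C^*$ acts effectively. Let $X^\circ\subset X^{\rm sy}$ be the open set where it acts freely. The space $R_{a_0}$ embeds the smooth variety $X^\circ/\C^*$ in a projective space. Let $E$ be the Euler field and $\theta=\iota_E\omega$. Then $d\theta=w\omega$, so a subvariety on which $\theta$ vanishes is isotropic and has dimension at most $m$.

Let $\xi_P$ be the Hamiltonian vector field of $P$. For $z\in X^\circ$ put $R_a(z)=\{P\in R_a\mid P(z)=0\}$. We shall often use that the linear map
\begin{equation}\label{onto}
R_a(z)\longrightarrow\ker\theta_z,\qquad P\mapsto\xi_P(z),
\end{equation}
is surjective. This holds because $dP(z)$ can be any covector which vanishes on $E$.

For $P\in R_a(z)$, let $C(P,z)$ be the Zariski closure of the cone over the local integral curve of $\xi_P$ through $z$. It is irreducible, and it is the smallest closed conical set which contains $z$ and is invariant under $\xi_P$. Its singular locus is also conical and invariant, so $z$ is a smooth point. In degree $n$, its ideal is the kernel of
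\begin{equation}\label{ideal}
R_n\ni f\longmapsto\big((\xi_P^if)(z)\big)_{i\ge0}.
\end{equation}
Hence $C(P,z)$ is defined over $\Bbbk(P,z)$. Moreover, its Hilbert function is lower semicontinuous on the irreducible variety of pairs $(P,z)$, and is largest for generic pairs. Let $\ell(a)$ be the dimension of $C(P,z)$ for a generic pair with $\deg P=a$.

If $P'(z)\neq0$, then $C(PP',z)=C(P,z)$. Thus $\ell(a)$ is nondecreasing. It has a constant value $\ell\le2m-1$ for large $a$, and $\dim C(P,z)\le\ell$ for all pairs.

\begin{lemma}\label{seed}
We have $\ell\ge3$.
\end{lemma}
\begin{proof}
Near a point $p$ of $X^\circ/\C^*$, the form $\theta$ is a multiple of a contact form. In analytic coordinates centered at $p$ we may take this form to be $\alpha=d\zeta-\sum_{i=1}^{m-1}y_i\,dx_i$. Let $\lambda$ be irrational. Choose $P$ whose $2$-jet at $p$, in a local trivialization, is $\zeta-\lambda\sum x_iy_i$. On the hypersurface $H$ defined by $P$, the $x_i,y_i$ are coordinates and $d\alpha=\sum dx_i\wedge dy_i$. The vector field $v$ on $H$ with $\iota_vd\alpha=\alpha$ is
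\[v=\sum_i\big(\lambda x_i\partial_{x_i}+(1-\lambda)y_i\partial_{y_i}\big)+\text{terms of higher order}.\]
Away from its zeros, the integral curves of $v$ are the images of those of $\xi_P$.

Choose $f_0,f_1,f_2\in R_{a_0}$ such that $g_1=f_1/f_0$ and $g_2=f_2/f_0$ agree with $x_1$ and $y_1$ to first order at $p$. Suppose that $\ell\le2$. Then the Hilbert functions of all $C(P,z)$ are bounded by one linear function. So for large $n$, the $(n+1)^2$ functions $g_1^ig_2^k$ with $0\le i,k\le n$ are linearly dependent on every integral curve of $v$ near $p$. Their Wronskian with respect to $v$ therefore vanishes identically.

However, the lowest term of this Wronskian is a monomial times the Vandermonde determinant of the distinct numbers $i\lambda+k(1-\lambda)$. This is a contradiction.
\end{proof}

We write $\xi_i$ for $\xi_{P_i}$ from now on.

\begin{lemma}\label{glue}
Let $\ell(a)=\ell$, let $z\in X^\circ$ be generic, and let $(P_1,P_2)\in R_a(z)^2$ be generic over $\Bbbk(z)$. Put $Z_i=C(P_i,z)$. Then $T_zZ_1\cap\ker dP_2\subset T_zZ_2$.
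\end{lemma}
\begin{proof}
By \eqref{onto} and $m\ge2$ we have $\{P_1,P_2\}(z)\ne0$. So $Z_1\cap\{P_2=0\}$ has a unique component $D$ through $z$, and $T_zD=T_zZ_1\cap\ker dP_2$. We shall show that $D\subset Z_2$.

Choose $P_0\in R_{2a}$ with $P_0(z)\ne0$. Choose $z_1$ near $z$ on the integral curve of $\xi_1$, with $P_2(z_1)\ne0$. Let $\Gamma\subset X^\circ\setminus\{P_0=0\}$ be a smooth irreducible curve through $z_1$, transversal to $\{P_1=0\}$. We denote $z_1\in\Gamma$ by $0$, and let $t$ be the function $P_1P_2/P_0$ on $\Gamma$. For $\gamma\in\Gamma$, the element
\[P_\gamma=P_1P_2-t(\gamma)P_0\]
vanishes at $\gamma$. Let $\Z\subset\Gamma\times X$ be the Zariski closure of the cones over the local integral curves of $\xi_{P_\gamma}$ through $\gamma$, for $\gamma$ near $0$. This is a family. By \eqref{ideal}, its very general fiber is $C(P_\gamma,\gamma)$, which has dimension at most $\ell$. The fiber $\Z_0$ contains $C(P_1P_2,z_1)=Z_1$. So all fibers have dimension $\ell$.

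The function $P_2$ is not identically zero on $\Z$. Let $W$ be a component of its zero set which contains $\{0\}\times D$. On $\Z$ we have $P_1P_2=tP_0$, and $P_0(z)\neq0$. Hence $t$ vanishes on $W$, and $W$ is a component of $\Z_0$.

Let $y\in W$ be general. Since $z\in W$, we have $P_0(y)\ne0$ and $\{P_1,P_2\}(y)\neq0$. The nearby fibers of $\Z$ are tangent to
\[\xi_{P_\gamma}=P_2\xi_1+P_1\xi_2-\frac{P_1P_2}{P_0}\xi_0.\]
Evaluate this at the points $z_n\to y$ of Lemma~\ref{tangent}, and divide by $\max(|P_1(z_n)|,|P_2(z_n)|)$. As $P_2(z_n)\to0$, a subsequence converges to a vector $c_1\xi_1+c_2\xi_2\in T_yW$ with $(c_1,c_2)\ne0$. Since $P_2$ vanishes on $W$, we get $c_1=0$.

Thus $W$ is invariant under $\xi_2$. It contains $z$, so it contains $Z_2$. Both have dimension $\ell$, and so $D\subset W=Z_2$.
\end{proof}

\begin{prop}\label{dense}
We have $\ell=2m-1$.
\end{prop}
\begin{proof}
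Let $a$ and $z$ be as in Lemma~\ref{glue}, and let $(P_1,P_2,P_3)\in R_a(z)^3$ be generic over $\Bbbk(z)$. Put $V_i=T_zC(P_i,z)$. Since $V_k\subset\ker dP_k$, Lemma~\ref{glue} gives
\[V_i\cap V_k=V_i\cap\ker dP_k\qquad(i\ne k),\]
and this space has dimension $\ell-1\ge2$. In particular $V_1\cap V_2$ is not spanned by $E$, so the generic covector $dP_3$ does not vanish on it. Hence $V_1\cap V_3$ and $V_2\cap V_3$ are different hyperplanes of $V_3$, and $V_3\subset V_1+V_2$.

In particular $\xi_3(z)\in V_1+V_2$. The space on the right is defined over $\Bbbk(z,P_1,P_2)$, so \eqref{onto} gives $\ker\theta_z\subset V_1+V_2$. Comparing dimensions, we get $2m-1\le\ell+1$.

Suppose that $\ell=2m-2$. Then $V_1\subset\ker\theta_z$, and the same holds for every generic pair. Let $z'$ be a generic point of $C(P_1,z)$ over $\Bbbk(P_1,z)$. The pair $(P_1,z')$ specializes to $(P_1,z)$, so it is generic, and $C(P_1,z')=C(P_1,z)$. Therefore $\theta$ vanishes on $C(P_1,z)$, and $2m-2\le m$. This gives $\ell\le2$, contrary to Lemma~\ref{seed}.
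\end{proof}

\subsection{Proof of Theorem~\ref{minimal}}
Put $r=4m+2$. Write $a=a_1+\cdots+a_r$ with $\ell(a_i)=2m-1$ for all $i$, and let $(P_0,P_1,\ldots,P_r)$ be a generic point of $R_a\times R_{a_1}\times\cdots\times R_{a_r}$. Put $H_i=\{P_i=0\}$.

Suppose that the theorem fails. Then it fails for all generic $P$. In particular it fails for $P_1\cdots P_r-tP_0$, for all but countably many $t\in\C$. The conical subvarieties of $X$ are parametrized by countably many varieties, and being coisotropic is a constructible condition. We therefore obtain a conical family $\Z\subset\Gamma\times X$ and a nonconstant function $t$ on $\Gamma$ such that
\[P_1\cdots P_r=tP_0\quad\text{on }\Z,\]
and such that the general fibers are coisotropic of dimension less than $2m-1$. After completing $\Gamma$ over the $t$-line, we may assume that $t$ vanishes at a point $0\in\Gamma$. Put $W=\Z_0$. By (L), all components of $W$ are coisotropic. We shall show that $\dim W\ge2m-1$, which is a contradiction.

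\medskip\noindent\emph{Step 1: if $z\in W\cap X^\circ\cap H_i$, $i\ge1$, and $P_0(z)\ne0$, then $C(P_i,z)\subset W$.}
The function $P_i$ is not identically zero on $\Z$, since $tP_0$ is not. Take a component of its zero set through $(0,z)$. On this component $t$ vanishes, so it is a component of $W$. It is coisotropic and lies in $H_i$. Hence it is invariant under $\xi_i$.

\medskip
Call $(i,z)$ \emph{admissible} if $i\ge1$, $z\in X^\circ\cap H_i$, $C(P_i,z)\subset W$ and $\dim C(P_i,z)\ge2$. Call an admissible pair \emph{good} if $P_i$ is generic in $R_{a_i}(z)$ over $\Bbbk(z)$.

\medskip\noindent\emph{Step 2: there is an admissible pair.}
A component $W_1$ of $W$ lies in some $H_i$ with $i\ge1$, and it is invariant under $\xi_i$. We first show that it meets $X^\circ$. Otherwise $W_1\cap X^{\rm sy}$ lies in a component of the fixed locus of a root of unity $\zeta\ne1$. This component is a proper subvariety, which is symplectic if $\zeta^w=1$ and isotropic if $\zeta^w\neq1$. Since $W_1$ is coisotropic, the component is Lagrangian and dense in $W_1$. So $W_1$ is defined over $\Bbbk$, and the generic $P_i$ cannot vanish on it.

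By \eqref{onto}, the condition that $P(z)=0$ and $\xi_P(z)\in\C E(z)$ has codimension $2m-1$ in $R_{a_i}$ for each $z\in X^\circ$. For $P=P_i$, the set of such $z$ therefore has dimension at most $1$. As $\dim W_1\ge m\ge2$, the pair $(i,z)$ is admissible for general $z\in W_1$.

\medskip\noindent\emph{Step 3: if $(i,z)$ is admissible, there is a good pair $(k,z')$ such that $z'$ is a generic point of $C=C(P_i,z)$ over $\mathbb K=\Bbbk(P_i,z)$.}
The field $\Bbbk(z)$ has transcendence degree at most $2m$ over $\Bbbk$. Adjoin the $P_k$ with $1\le k\le r$, $k\ne i$, to $\mathbb K$ one at a time. At most $2m$ of them fail to be generic over the field built so far. So there is a set $\Lambda$ of $2m+1$ indices such that $(P_k)_{k\in\Lambda}$ is generic over $\mathbb K$.

For $k\in\Lambda$, let $D_k$ be a component of $C\cap H_k$. It has dimension $\dim C-1\ge1$, and it lies in no $H_l$ with $l\in\Lambda\setminus\{k\}$. Let $\mathbb K'$ be the algebraic closure of $\Bbbk(P_1,\ldots,P_r,z)$. We can choose $\mathbb K'$-points of the $D_k$ which are pairwise distinct in $\operatorname{Proj}R$. As $a\ge2ma_0$, they impose $2m+1$ independent linear conditions on $R_a$. But $P_0$ has transcendence degree at least $\dim R_a-2m$ over $\mathbb K'$. So $P_0$ does not vanish on some $D_k$.

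Let $z'$ be a generic point of this $D_k$ over $\mathbb K'(P_0)$. Then $P_0(z')\ne0$. The pair $(P_k,z')$ has transcendence degree $\dim R_{a_k}+\dim C-1$ over $\mathbb K$. It is therefore a generic point of the irreducible variety
\[\{(P,y)\in R_{a_k}\times(C\setminus\{0\})\mid P(y)=0\}.\]
Hence $z'$ is generic in $C$, so $z'\in X^\circ$, and $P_k$ is generic in $R_{a_k}(z')$ over $\mathbb K(z')$. By \eqref{onto}, $\xi_k(z')\notin\C E(z')$. By Step 1, the pair $(k,z')$ is good.

\medskip\noindent\emph{Step 4: conclusion.}
Let $L(z)$ be the smallest closed conical subvariety of $X$ which is defined over $\Bbbk$ and contains $z$. By Steps 2 and 3 good pairs exist. Choose one, $(i,z)$, with $\dim L(z)$ maximal, and apply Step 3 to it. We have $L(z')\supset C(P_i,z)\ni z$. By maximality $L(z')=L(z)$, and so $\xi_i(z)\in T_zL(z)$.

This tangent space is defined over $\Bbbk(z)$, so \eqref{onto} gives $\ker\theta_z\subset T_zL(z)$. If $L(z)\neq X$, then $L(z)$ is a hypersurface on which $\theta$ vanishes. This is impossible, as $2m-1>m$. Thus $L(z)=X$, and $(P_i,z)$ is a generic pair after rescaling $z$. By Proposition~\ref{dense}, the subvariety $C(P_i,z)$ of $W$ has dimension $2m-1$. \qed

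\section{The support of a simple module}\label{supp}

Theorem~\ref{minimal} says nothing about modules supported on $\overline\Orb\setminus\Orb$. The following result rules them out. Related statements for the usual filtration are obtained in \cite{Lo2} by means of quantized slices. We need arbitrary Kazhdan filtrations, and use a different method.

\begin{thm}\label{support}
Fix a datum, and let $S\in\W$ be a nonzero $A$-module with $JS=S$. Then every component of $\V(S)$ of maximal dimension meets $\Orb$.
\end{thm}

The proof compares two estimates for the size of the translates of $S$ by powers of an ample line bundle.

\subsection{Twisting by line bundles}
Let $\U_\lambda$ be the minimal primitive quotient of $\U$ which maps onto $A$. By \cite{BB} there is a sheaf $\mathcal D$ of twisted differential operators on $\B$ such that $H^0(\mathcal D)=\U_\lambda$, and $H^0(\mathcal D\otimes_{\U_\lambda}M)=M$ for all $\U_\lambda$-modules $M$. Let $\mathcal L$ be a very ample equivariant line bundle on $\B$. Put $F_n=H^0(\mathcal L^n)$ and $F=\bigoplus_{n\ge0}F_n$. For a finitely generated $\U_\lambda$-module $M$, define $\Delta_nM$ as the image of the $\g$-module map
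\[F_n\otimes M\longrightarrow H^0\big(\mathcal L^n\otimes_{\mathcal O}(\mathcal D\otimes_{\U_\lambda}M)\big).\]
This is functorial in $M$, and $\Delta M=\bigoplus_n\Delta_nM$ is a module over the smash product $F\#\U$.

Give an $h$-eigenvector in $F$ of eigenvalue $i$ the Kazhdan degree $i$. Then $\gr(F\#\U)=F\otimes\C[\g^*]$, and commutators still lower the degree by $2$. A good filtration of $M$ induces good filtrations of $F_n\otimes M$ and of $\Delta_nM$. The module $\gr\Delta M$ is a quotient of $F\otimes\gr M$. It is graded by $n$, so it defines a coherent sheaf on $\B\times\g^*$. Its support $\widetilde\V(M)$ lies in $\B\times\V(M)$.

\begin{lemma}\label{upstairs}
The variety $\widetilde\V(M)$ lies in $T^*\B\subset\B\times\g^*$, and its components are coisotropic in $T^*\B$. Let $Y$ be a component of $\V(M)$. For large $n$, $\mult_Y\Delta_nM$ is a polynomial in $n$. Its degree is the dimension of the fiber of $\widetilde\V(M)$ over the generic point of $Y$, and it is zero if this fiber is empty.
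\end{lemma}
\begin{proof}
Let $\mathfrak n^\circ\subset\mathcal O\otimes\g$ be the bundle with fiber $[\mathfrak b,\mathfrak b]$ at $\mathfrak b\in\B$. Its local sections act by zero on $\mathcal L^n$ and on $\mathcal D$-modules. So $H^0(\mathcal L^k\otimes\mathfrak n^\circ)\subset F_k\otimes\g$ annihilates $\Delta M$. This space is stable under $h$, so its symbols annihilate $\gr\Delta M$. Taking $k$ large, we see that $x\in\mathfrak b$ for each $(\mathfrak b,x)\in\widetilde\V(M)$. Since $x$ is nilpotent, $(\mathfrak b,x)\in T^*\B$.

By Gabber's theorem, the radical of the annihilator of $\gr\Delta M$ is closed under the Poisson bracket. This property passes to the ideal sheaf of $\widetilde\V(M)$ in $\mathcal O\otimes\C[\g^*]$. Restriction from the latter sheaf to $T^*\B$ is a Poisson map, so the components are coisotropic.

The last claim is Hilbert's theorem for $\gr\Delta M$ localized at the generic point of $Y$.
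\end{proof}

\subsection{Proof of Theorem~\ref{support}}
Let $d=\GK S$, let $Y$ be a $d$-dimensional component of $\V(S)$, and let $\Orb'\subset\overline\Orb$ be the orbit of its general point. We must show that $\Orb'=\Orb$.

\medskip\noindent\emph{The lower bound.}
Since $\mathcal L^n$ is globally generated, the natural $\g$-module map $S\to F_n^*\otimes\Delta_nS$ is injective. Hence $\mult_Y\Delta_nS>0$ for all $n$. By Lemma~\ref{upstairs}, a coisotropic component of $\widetilde\V(S)$ dominates $Y$. By Lemma~\ref{springer}(ii), its general fiber has dimension at least $\delta(\Orb')$. Lemmas~\ref{upstairs} and~\ref{growth} now give a constant $c>0$ with
\begin{equation}\label{lower}
\deg_d\Delta_nS\ge c\,n^{\delta(\Orb')}\qquad\text{for large }n.
\end{equation}

\noindent\emph{The upper bound.}
Apply $\Delta_n$ to the left module $J$, using the filtration induced by the usual filtration of $A$. By functoriality $\Delta_nJ$ is a right $A$-module. It is a quotient of $F_n\otimes J$, so $(\Delta_nJ)J=\Delta_nJ$. The filtration of $\Delta_nJ$ is stable under the adjoint action. So the left and right actions of $\C[\g^*]$ on $\gr\Delta_nJ$ coincide.

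Every nonzero right ideal of $A$ has associated variety $\overline\Orb$. Therefore the reduced rank of the right module $\Delta_nJ$ is at most $\mult_{\overline\Orb}\Delta_nJ$. By Lemma~\ref{upstairs} for the zero datum, this number is $O(n^{\delta(\Orb)})$. By Lemma~\ref{gens}, the right module $\Delta_nJ$ has generators $b_1,\ldots,b_{p_n}$ with $p_n=O(n^{\delta(\Orb)})$.

Each $v\in S$ gives a homomorphism $J\to S$, $x\mapsto xv$. Applying $\Delta_n$ to these, we get a linear map
\[\beta:\Delta_nJ\otimes_AS\longrightarrow\Delta_nS,\qquad (fx)\otimes v\mapsto f(xv)\quad(f\in F_n,\ x\in J).\]
Let $J_0$ be a finite dimensional $G$-stable subspace which generates $J$. As $JS=S$, the $\g$-module map $J_0\otimes S\to S$ is surjective. Since good filtrations are equivalent, there is a constant $c_1$ with $\K_kS\subset J_0\K_{k+c_1}S$ for all $k$. Furthermore, $F_nJ_0\subset\sum_ib_iA_0$ for a finite dimensional subspace $A_0\subset A$. So for a constant $c_2$, which depends on $n$ but not on $k$,
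\[\K_k\Delta_nS\subset\sum_{i=1}^{p_n}\beta(b_i\otimes\K_{k+c_2}S).\]
Letting $k\to\infty$ we obtain
\[\deg_d\Delta_nS\le p_n\deg_dS=O(n^{\delta(\Orb)}).\]
Together with \eqref{lower}, this gives $\delta(\Orb')\le\delta(\Orb)$. Hence $\dim\Orb'\ge\dim\Orb$ and $\Orb'=\Orb$. \qed

\section{Simple modules}\label{simples}

\subsection{The construction}
Fix a datum with $e\in\overline\Orb$ and $j\le s-2$. Then $\dim X_\Orb\ge4$, so Theorem~\ref{minimal} applies to the closure of each component of $X_\Orb$. Choose $\Bbbk$ so that the datum and these components are defined over it. Let $P\in\C[\Sigma]^{\bM}$ be a generic homogeneous element of sufficiently large and divisible degree. Its restriction to each of these closures is again generic.

\begin{prop}\label{dimension}
Let $S\in\W$ be a nonzero $A$-module such that $JS=S$ and $P$ vanishes on $\V(S)$. Then $\GK S=2s-j-1$, and some component of $\V(S)$ is the closure of a component of $\Sigma\cap\Orb\cap\{P=0\}$.
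\end{prop}
\begin{proof}
Let $Y\subset\Sigma$ be a component of $\V(S)$ of maximal dimension. By Theorem~\ref{support} it meets $\Orb$. By Gabber's theorem it is the preimage of a conical coisotropic subvariety of $\overline{X_\Orb}$, on which $P$ vanishes. By Theorem~\ref{minimal} this subvariety has dimension $2s-2j-1$. Hence $\dim Y=2s-j-1$, and Lemma~\ref{growth} completes the proof.
\end{proof}

Let $u\in Q$ be a lift of $P$ as in Lemma~\ref{lift}, and define
\[N=Q/(IQ+Qu)\in\W.\]

\begin{prop}\label{exist}
We have $JN\ne0$. Every simple quotient of $JN$ has annihilator $I$ and Gelfand--Kirillov dimension $2s-j-1$.
\end{prop}
\begin{proof}
Choose a basis $x_1,\ldots,x_j$ of $\m$ consisting of $h$-eigenvectors, in order of increasing eigenvalue. Each initial segment spans an ideal of $\m$. So $N$ is obtained from $A$ by taking successive cokernels of the right multiplications by
\[x_1-\chi(x_1),\ \ldots,\ x_j-\chi(x_j),\ u.\]

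The hypersurface defined by the generic element $P$ meets $X_\Orb$, so there is a point $y\in\Sigma\cap\Orb$ with $P(y)=0$. The Cohen--Macaulay locus of $\gr A$ is open, nonempty and $G$-stable, so it contains $\Orb$. The symbols of the $j+1$ elements above cut out a subvariety of codimension $j+1$ in $\Orb$. Hence they form a regular sequence on $(\gr A)_y$. Repeated use of Lemma~\ref{cut} gives $y\in\V(N)$. Since $\V(N/JN)$ does not meet $\Orb$, we get $JN\ne0$.

The module $JN$ is finitely generated, so it has a simple quotient $S$. From $J^2=J$ we get $JS=S$, and so $\Ann S=I$. The function $P$ vanishes on $\V(N)\supset\V(S)$, and Proposition~\ref{dimension} applies.
\end{proof}

\subsection{Classification of the dimensions}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be simple with annihilator $I$. For the zero datum, Theorem~\ref{support} shows that $\V(S)$ contains a coisotropic subvariety of $\Orb$. So $\GK S$ is an integer which is at least $s$. The prime noetherian ring $A$ is not artinian, so it has no minimal left ideal. Thus every maximal left ideal is essential and contains a regular element. This gives $\GK S\le2s-1$.

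The value $d=s$ is attained by a simple highest weight module, by theorems of Duflo and Joseph, see \cite{Ja}. If $s<d\le2s-1$, put $j=2s-1-d$, so that $0\le j\le s-2$. Lemma~\ref{data} provides a datum with $e\in\overline\Orb$ and $\dim\m=j$. Proposition~\ref{exist} then provides the module.

Finally, there are continuum many elements $P$ of the chosen degree which are algebraically independent over $\Bbbk$. No two of the hypersurfaces $\Sigma\cap\Orb\cap\{P=0\}$ have a common component. By Proposition~\ref{dimension}, a given simple module arises from only finitely many of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{range}]
Every nilpotent orbit belongs to some primitive ideal, by \cite{Pr1,Pr2}; see also \cite{Lo1}. By Theorem~\ref{main}, the set of dimensions is therefore the union of the integer intervals $[s,2s-1]$, where $2s$ runs over the dimensions of the nonzero nilpotent orbits. The smallest $s$ is $s_0=h^\vee-1$ by \cite{Wa}, and the largest is $\nu$. It remains to show that there are no gaps.

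The minimal orbit is a cone which spans $\g$. So a regular element is a sum of elements of this orbit. Along the partial sums, the rank of $\ad$ goes from $0$ to $2\nu$ in steps of at most $2s_0$. Every adjoint orbit has the dimension of some nilpotent orbit, see \cite{BK}. Hence consecutive values $s<s'$ satisfy $s'\le s+s_0\le2s$.
\end{proof}

\subsection{Simple modules of maximal dimension}

\begin{proof}[Proof of Theorem~\ref{generic}]
We use the zero datum. With the usual grading we may take $a_0=1$. There are finitely many nilpotent orbits, so a very general symbol $P$ of large degree works for all of them at once.

(i) Put $I=\Ann S$. The module $S$ is generated by a vector killed by $u$, so $P$ vanishes on $\V(S)$. For $s\ge2$ we apply Proposition~\ref{dimension}. For $s=1$ we apply \eqref{bounds}.

(ii) Here $J=A$. By Bertini's theorem, $Y=\overline\Orb\cap\{P=0\}$ is irreducible and generically reduced. The module $N=A/Au$ is nonzero by Proposition~\ref{exist}. Since $\gr N$ is a quotient of $\gr A/(P)$, we have $\mult_YN\le1$. By Proposition~\ref{dimension}, every nonzero subquotient of $N$ has positive multiplicity along $Y$. Hence $N$ is simple.

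(iii) By Kostant's theorem, $\gr\U_\lambda=\C[\mathcal N]$ is a Cohen--Macaulay domain of dimension $2\nu\ge4$. So (i) and (ii) apply, and $\gr(\U_\lambda/\U_\lambda u)=\C[\mathcal N]/(P)$. It remains to show that this graded module is free over the symmetric algebra of $\h$, since a homogeneous basis then lifts to a $\U(\h)$-basis.

Put $r=\dim\h$, and let $\B_i$ be the set of $\mathfrak b\in\B$ with $\dim(\h\cap\mathfrak b)=i$. It lies in finitely many fixed loci of $i$-dimensional tori. The codimension of such a locus is the number of positive roots which are nontrivial on the torus, and this number is at least $i$. Over $\B_i$, the fibers of $\mu^{-1}(\h^\perp)\to\B$ have dimension $\nu-r+i$. Therefore $\dim(\mathcal N\cap\h^\perp)\le2\nu-r$.

It follows that $\mathcal N\cap\h^\perp$ has pure dimension $2\nu-r>0$, and $P$ vanishes on none of its components. So a basis of $\h$, together with $P$, is a homogeneous regular sequence in $\C[\mathcal N]$. Consequently the basis of $\h$ is a regular sequence on $\C[\mathcal N]/(P)$, which proves freeness.
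\end{proof}

\begin{thebibliography}{GKM}
\small
\bibitem[BM]{BM} P.~Batra, V.~Mazorchuk, Blocks and modules for Whittaker pairs, J. Pure Appl. Algebra 215 (2011), 1552--1568.
\bibitem[BB]{BB} A.~Beilinson, J.~Bernstein, Localisation de $\g$-modules, C. R. Acad. Sci. Paris 292 (1981), 15--18.
\bibitem[BL]{BL} J.~Bernstein, V.~Lunts, On non-holonomic irreducible $D$-modules, Invent. Math. 94 (1988), 223--243.
\bibitem[Bl]{Bl} R.~Block, The irreducible representations of the Lie algebra $\mathfrak{sl}(2)$ and of the Weyl algebra, Adv. Math. 39 (1981), 69--110.
\bibitem[BK]{BK} W.~Borho, H.~Kraft, \"Uber Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen, Comment. Math. Helv. 54 (1979), 61--104.
\bibitem[CG]{CG} N.~Chriss, V.~Ginzburg, Representation theory and complex geometry, Birkh\"auser, 1997.
\bibitem[Co]{Co} S.~C.~Coutinho, $d$-simple rings and simple $D$-modules, Math. Proc. Cambridge Philos. Soc. 125 (1999), 405--415.
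\bibitem[CP]{CP} S.~C.~Coutinho, J.~V.~Pereira, On the density of algebraic foliations without algebraic invariant sets, J. Reine Angew. Math. 594 (2006), 117--135.
\bibitem[Ga]{Ga} O.~Gabber, The integrability of the characteristic variety, Amer. J. Math. 103 (1981), 445--468.
\bibitem[GG]{GG} W.~L.~Gan, V.~Ginzburg, Quantization of Slodowy slices, Int. Math. Res. Not. 2002, 243--255.
\bibitem[GKM]{GKM} D.~Grantcharov, L.~Krizka, V.~Mazorchuk, Simple $\mathfrak{sl}_2$-modules that are torsion free $U(\h)$-modules of rank $1$, arXiv:2603.04303.
\bibitem[GH]{GH} P.~Griffiths, J.~Harris, On the Noether--Lefschetz theorem and some remarks on codimension-two cycles, Math. Ann. 271 (1985), 31--51.
\bibitem[Ja]{Ja} J.~C.~Jantzen, Einh\"ullende Algebren halbeinfacher Lie-Algebren, Springer, 1983.
\bibitem[Jo]{Jo} A.~Joseph, On the associated variety of a primitive ideal, J. Algebra 93 (1985), 509--523.
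\bibitem[Ko]{Ko} B.~Kostant, On Whittaker vectors and representation theory, Invent. Math. 48 (1978), 101--184.
\bibitem[KL]{KL} G.~Krause, T.~Lenagan, Growth of algebras and Gelfand--Kirillov dimension, revised edition, Amer. Math. Soc., 2000.
\bibitem[Lo1]{Lo1} I.~Losev, Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. 23 (2010), 35--59.
\bibitem[Lo2]{Lo2} I.~Losev, Bernstein inequality and holonomic modules, Adv. Math. 308 (2017), 941--963.
\bibitem[Lu]{Lu} V.~Lunts, Algebraic varieties preserved by generic flows, Duke Math. J. 58 (1989), 143--170.
\bibitem[Ma]{Ma} O.~Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000), 537--592.
\bibitem[MR]{MR} J.~C.~McConnell, J.~C.~Robson, Noncommutative Noetherian rings, revised edition, Amer. Math. Soc., 2001.
\bibitem[Me]{Me} E.~M.~Mendon\c ca, $\U(\h)$-finite modules and weight modules I, arXiv:2411.18390.
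\bibitem[N1]{N1} J.~Nilsson, Simple $\mathfrak{sl}_{n+1}$-module structures on $\U(\h)$, J. Algebra 424 (2015), 294--329.
\bibitem[N2]{N2} J.~Nilsson, $\U(\h)$-free modules and coherent families, J. Pure Appl. Algebra 220 (2016), 1475--1488.
\bibitem[Pr1]{Pr1} A.~Premet, Enveloping algebras of Slodowy slices and the Joseph ideal, J. Eur. Math. Soc. 9 (2007), 487--543.
\bibitem[Pr2]{Pr2} A.~Premet, Primitive ideals, non-restricted representations and finite $W$-algebras, Mosc. Math. J. 7 (2007), 743--762.
\bibitem[St1]{St1} J.~T.~Stafford, Generating modules efficiently: algebraic $K$-theory for noncommutative Noetherian rings, J. Algebra 69 (1981), 312--346.
\bibitem[St2]{St2} J.~T.~Stafford, Non-holonomic modules over Weyl algebras and enveloping algebras, Invent. Math. 79 (1985), 619--638.
\bibitem[Wa]{Wa} W.~Wang, Dimension of a minimal nilpotent orbit, Proc. Amer. Math. Soc. 127 (1999), 935--936.
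\end{thebibliography}

\end{document}
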